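\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\add}{add}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Dim}{\mathbf{dim}}
\def\F{\mathbb F}\def\Z{\mathbb Z}\def\C{\mathcal C}\def\E{\mathcal E}
\def\Ha{\mathcal H}\def\T{\mathcal T}\def\A{\mathcal A}\def\R{\mathcal R}
\def\M{\mathcal M}\def\Oo{\mathcal O}\def\I{\mathfrak I}
\def\B{\widetilde B}\def\lr#1{\langle #1\rangle}

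\begin{document}
\title[Quantum cluster algebras via Hall algebras]{Quantum cluster algebras via Hall algebras\\ of 2-Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\E$ be a Hom-finite 2-Calabi--Yau category over $\F_q$, either Frobenius exact or triangulated with invertible exchange matrix. Suppose that $\E$ has a cluster structure, and that one of its cluster-tilting objects has a Jacobian stable endomorphism algebra. We study the Hall algebra which counts all extensions in $\E$.

We prove that the subalgebra generated by the reachable rigid objects maps onto the quantum cluster algebra with parameter $q^2$, and that these objects go to the quantum cluster monomials. The kernel is the saturation of the ideal generated by the classical exchange relations. No acyclicity is assumed, and neither the Hall algebra nor the kernel depends on an initial seed.

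The homomorphism is a new quantum cluster character, given by a weighted count of two-step flags of submodules. The weights are Frobenius traces on nearby cycles for a degeneration of $\F_{q^2}$ to the dual numbers.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
The additive categorification of the cluster algebras of Fomin and Zelevinsky \cite{FZ} began with the cluster categories of \cite{BMRRT}. It now takes place in general 2-Calabi--Yau categories with cluster-tilting objects \cite{Amiot,BIRS,FK}. The link with the algebra is a cluster character $M\mapsto x_M$ \cite{CC,Palu}. It satisfies $x_Mx_N=x_{M\oplus N}$, and
\begin{equation}\label{CKrel}
x_{M\oplus N}=x_E+x_{E'}
\end{equation}
when $\Ext^1(M,N)$ is one-dimensional and $E,E'$ are the middle terms of the non-split extensions in the two directions. For larger extension spaces, Caldero and Keller \cite{CK} found in finite type a formula whose right hand side runs over all non-split triangles. Its resemblance to a Hall product led to the expectation that cluster algebras, and their quantizations \cite{BZ}, come from a Hall algebra of the cluster category.

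For acyclic seeds, quantum cluster characters were constructed by Rupel \cite{Rupel} and Qin \cite{Qin}. They were related to Hall algebras of hereditary algebras in \cite{BR,FPZ,CDZ}. Recently Fu and Zhang \cite{FuZ} embedded acyclic quantum cluster algebras in a quotient of a derived Hall subalgebra, and proved that this quotient is invariant under the Auslander--Reiten translation and under mutations at sinks. In all these works the product is computed in the module category or the derived category of one acyclic seed. Beyond the acyclic case, quantum cluster variables have been described through Donaldson--Thomas theory \cite{KS,Nagao,Efimov,Davison}, again starting from the module category of one seed. Xiao, Xu and Yang \cite{XXY} proved multiplication formulas in 2-Calabi--Yau categories for characters carrying auxiliary weight functions.

The derived Hall algebra of To\"en \cite{Toen} and Xiao--Xu \cite{XX} requires a finiteness condition which cluster categories do not satisfy. There are substitutes for odd periodic categories \cite{XC}, for odd Calabi--Yau categories \cite{GH} and for stable categories \cite{Bridgeland,Gorsky}. Gorsky and Haiden \cite{GH} also attach an extended Hall algebra to the cluster category of a Jacobi-finite quiver with potential. As far as we know, none of these algebras has been shown to produce a quantum cluster algebra.

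\subsection{Goal}
Our goal is to obtain quantum cluster algebras from the Hall algebra of the 2-Calabi--Yau category $\E$ itself, for quivers which may have oriented cycles. This algebra $\Ha(\E)$ has a basis $u_M$ indexed by the isomorphism classes of objects, and
\begin{equation}\label{hall}
u_Lu_M=q^{-\beta(L,M)}\sum_{\epsilon\in\Ext^1(L,M)}u_{E_\epsilon},
\end{equation}
where $E_\epsilon$ is the middle term of $\epsilon$. For a Frobenius category it is the ordinary Ringel--Hall algebra in a rescaled basis. For a triangulated category it is To\"en's formula, with the divergent truncated Euler form replaced by a canonical form $\beta$.

Let $\Ha^{ex}(\E)$ be the subalgebra generated by the reachable rigid objects. Our main result (Theorem \ref{main}) is an isomorphism
\[
\Ha^{ex}(\E)/\I\;\cong\;\A_{q^2}(\Lambda,\B)
\]
which sends these objects to the quantum cluster monomials. Here $\I$ is the saturated ideal generated by the elements $u_{M\oplus N}-u_E-u_{E'}$ attached to the exchange pairs. Thus the quantum cluster algebra is obtained by imposing the classical relation \eqref{CKrel}, with no powers of $q$, on the Hall algebra. The parameter is $q^2$, not $q$ as in the hereditary theory; this is forced by the commutation relations in $\Ha(\E)$.

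The difficulty is to show that the quotient does not collapse. For this we construct a quantum cluster character $M\mapsto X_M$ (Definition \ref{char}) such that
\begin{equation}\label{mult}
X_RX_M=q^{-\beta(R,M)}\sum_{\epsilon\in\Ext^1(R,M)}X_{E_\epsilon}
\end{equation}
for every reachable rigid object $R$ and every object $M$. It counts flags $U_1\subseteq U_2$ of submodules over the Jacobian algebra, with a weight $w(U_2/U_1)$. The weight has to solve an overdetermined linear system, and we find a solution geometrically (Theorem \ref{weight}).

Our way of counting submodules of middle terms descends from \cite{CK,Palu}. Deriving a Hall-type identity from a torus action on vanishing cycles is the idea behind the integral identity of Kontsevich and Soibelman \cite{KS}. The linear system for $w$ is modelled on multiplication by a simple module in the $\imath$Hall algebras of Lu and Wang \cite{LW}, and resembles the recursion for the quasi-$K$-matrix of Bao and Wang \cite{BW}.

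Unlike \cite{FuZ}, we treat only skew-symmetric exchange matrices. We do not prove \eqref{mult} when both factors are non-rigid.

\subsection{Organization}
Section 2 contains preliminaries on 2-Calabi--Yau categories, their Hall algebras and quantum cluster algebras. The weight function is constructed in Section 3. In Section 4 we define the character and prove \eqref{mult} for the initial cluster and its neighbours. In Section 5 we carry this formula along mutations and prove the main theorem.

\subsection{Convention and Notation}
We write $\F=\F_q$, with no restriction on $q$. Categories are $\F$-linear, essentially small, Hom-finite and Krull--Schmidt. Hall algebras and quantum tori are taken over $\mathbb C$, and rational powers of $q$ are positive real numbers. For $n\le m$, the standard bases of $\Z^m$ and $\Z^n$ are $(e_i)$ and $(\alpha_i)$. For $a\in\Z^m$ and $d\in\mathbb Q^n$ we put $a\cdot d=\sum_{i\le n}a_id_i$. The dimension vector of a module $U$ is $\Dim U$.

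\section{Preliminaries}
In this section we fix the categorical setting, define the Hall algebra, and attach a compatible pair to a cluster-tilting object.

\subsection{Cluster-tilting objects}
The category $\E$ is of one of two types.
\begin{itemize}
\item[(F)] $\E$ is a Frobenius exact category, and $\C$ is its stable category.
\item[(T)] $\E=\C$ is triangulated, and ``conflation'' means distinguished triangle.
\end{itemize}
We assume that $\C$ is 2-Calabi--Yau, that is, $\C(L,M)$ is bifunctorially dual to $\C(M,L[2])$. Put $\Ext^1(L,M)=\C(L,M[1])$ and $[L,M]^1=\dim\Ext^1(L,M)$. A class $\epsilon\in\Ext^1(L,M)$ gives a conflation $M\to E_\epsilon\to L$.

Let $T=T_1\oplus\dots\oplus T_m$ be a basic cluster-tilting object with non-projective summands $T_1,\dots,T_n$; in type (T), $m=n$. Put $J=\End_\C(T)$ and $F=\Ext^1(T,-)$, and let $[T']\in\Z^m$ be the multiplicity vector of $T'\in\add T$. We use the following standard facts \cite{KR,IY,Palu,FK}.
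\begin{itemize}
\item Every $M$ has a conflation $T''\to T'\to M$ with $T',T''\in\add T$. The index $\ind M=[T']-[T'']$ is well defined.
\item $F$ induces an equivalence from $\E/[\add T]$ to the category of finite-dimensional right $J$-modules.
\item For $k\le n$, there is a unique indecomposable $T_k^*\not\cong T_k$ such that $\mu_kT=T/T_k\oplus T_k^*$ is cluster-tilting. There are non-split conflations
\begin{equation}\label{exch}
T_k^*\to A_k\to T_k,\qquad T_k\to A_k'\to T_k^*,
\end{equation}
whose maps are minimal $\add(T/T_k)$-approximations.
\end{itemize}

We call $T$ \emph{admissible} if, for all $k\le n$, we have $[T_k,T_k^*]^1=1$ and the objects $A_k,A_k'$ have no common summand. Then $FT_k^*$ is the one-dimensional simple module $S_k$, and the quiver $Q$ of $J$ has no loops or 2-cycles. We orient $Q$ so that $J$-modules are representations of $Q$. In $\C$ we then have $A_k=\bigoplus_{a:k\to j}T_j$ and $A'_k=\bigoplus_{a:j\to k}T_j$.

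For $A\in\add T$ put $P_A=\C(T,A)$ and $U_A=\Hom_J(P_A,U)$, and abbreviate $P_{T_k},U_{T_k}$ to $P_k,U_k$. The maps $U_k\to U_{A_k}$ and $U_{A'_k}\to U_k$ are given by the arrows leaving and entering $k$. Let $\B$ be the $m\times n$ matrix with columns $b_k=[A_k']-[A_k]$. Its top $n\times n$ block $B$ is skew-symmetric.

Throughout the paper, $T$ is a fixed admissible cluster-tilting object such that:
\begin{itemize}
\item[(H1)] in type (T), $\det B\ne0$;
\item[(H2)] $J$ is the completed Jacobian algebra \cite{DWZ} of a potential $W$ on $Q$.
\end{itemize}
Condition (H1) is the one imposed in \cite{FuZ}; see Remark \ref{singular}. We may take $W$ to be a finite sum. Indeed, if the Jacobian ideal contains the $N$-th power of the arrow ideal, then by Nakayama's lemma it is unchanged when the cycles of length at least $N+2$ are deleted. So the $J$-modules are the nilpotent representations on which all $\partial_aW$ vanish.

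\subsection{Hall algebras}
Let $G$ be the split Grothendieck group of $\E$, tensored with $\mathbb Q$. For $\epsilon\in\Ext^1(L,M)$ put $\partial\epsilon=L+M-E_\epsilon\in G$, and define linear forms on $G$ by
\[
\rho_\epsilon(N)=\rk\big(\C(N,L)\to\Ext^1(N,M)\big),\qquad
\lambda_\epsilon(N)=\rk\big(\C(M,N)\to\Ext^1(L,N)\big).
\]
The long exact sequence and the Calabi--Yau duality give
\begin{equation}\label{defect}
[N,\partial\epsilon]^1=\rho_\epsilon(N)+\lambda_\epsilon(N).
\end{equation}

\begin{proposition}\label{beta}
There is a bilinear form $\beta$ on $G$ such that
\[
\beta(N,\partial\epsilon)=\rho_\epsilon(N),\quad \beta(\partial\epsilon,N)=\lambda_\epsilon(N),\quad \beta(L,M)+\beta(M,L)=[L,M]^1 .
\]
In type {\rm(T)} it is unique. In type {\rm(F)} we take
\[
\beta(L,M)=\tfrac12\big(\dim\E(L,M)-\dim\E(M,L)+[L,M]^1\big).
\]
\end{proposition}
\begin{proof}
In type (F), use \eqref{defect} and the left exactness of $\E(-,-)$.

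In type (T), we first show that any two classes $\epsilon,\epsilon'$ satisfy
\begin{equation}\label{recip}
\lambda_{\epsilon'}(\partial\epsilon)=\rho_\epsilon(\partial\epsilon').
\end{equation}
Extend their triangles by rotation to infinite sequences $(Y_r)$ and $(Y'_r)$, with $Y_0\to Y_1$ equal to $\epsilon$ and $Y'_{-1}\to Y'_0$ equal to $\pm\epsilon'[-1]$. The spaces $D^{p,r}=\C(Y'_{-p},Y_r)$ carry commuting differentials $d',d''$ with exact rows and columns. Let $z(p,r)$ and $b(p,r)$ be the dimensions of $\ker d'\cap\ker d''$ and $\operatorname{im}d'd''$ in $D^{p,r}$, and put $h=z-b$. By exactness, the ranks of $d'$ and $d''$ on $D^{p,r}$ are
\[
z(p+1,r)+b(p+1,r+1)\quad\text{and}\quad z(p,r+1)+b(p+1,r+1).
\]
Computing $\dim D^{p,r}$ from its row and from its column gives $h(p+1,r)=h(p,r+1)$. The two sides of \eqref{recip} are
\begin{align*}
&b(1,1)+h(1,0)-h(1,-1)+z(1,-2),\\
&b(1,1)+h(0,1)-h(-1,1)+z(-2,1).
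\end{align*}
They agree, since the shift gives $z(1,-2)=z(-2,1)$.

The Grothendieck group of $\C$ is a quotient of $\Z^n/B\Z^n$, so by (H1) the elements $\partial\epsilon$ span $G$. If $\sum c_\epsilon\partial\epsilon=0$, then $\sum c_\epsilon\rho_\epsilon$ kills every $\partial\epsilon'$ by \eqref{recip}, so it is zero. Hence the first equation defines a unique $\beta$. The second follows from \eqref{recip}, and the third from \eqref{defect}.
\end{proof}

Forms of this kind appear in \cite{GLS,CCJ} as sources of compatible pairs. Let $\Ha(\E)$ be the vector space with basis $(u_M)$ and product \eqref{hall}. The proof below for type (T) uses the octahedral axiom in the manner of \cite{XX}.

\begin{proposition}
$\Ha(\E)$ is an associative algebra with unit $u_0$.
\end{proposition}
\begin{proof}
In type (F), the form $c(L,M)=\dim\E(L,M)-\beta(L,M)$ is symmetric and additive on conflations. So $[M]=q^{c(M,M)/2}u_M$ satisfies $[L][M]=|\E(L,M)|^{-1}\sum_\epsilon[E_\epsilon]$. This is the Ringel--Hall algebra of the exact category $\E$ \cite{Hubery,Bridgeland}.

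In type (T), after removing the factor $q^{-\beta(L,M)-\beta(L,N)-\beta(M,N)}$, the products $(u_Lu_M)u_N$ and $u_L(u_Mu_N)$ become
\[
\sum_{\epsilon\in\Ext^1(L,M)}q^{\lambda_\epsilon(N)}\!\!\sum_{\eta\in\Ext^1(E_\epsilon,N)}\!\!u_{E_\eta},\qquad
\sum_{\zeta\in\Ext^1(M,N)}q^{\rho_\zeta(L)}\!\!\sum_{\xi\in\Ext^1(L,E_\zeta)}\!\!u_{E_\xi}.
\]
Fix $\epsilon,\zeta$ and triangles
\[
M\xrightarrow{a}E_\epsilon\xrightarrow{b}L\xrightarrow{\epsilon}M[1],\qquad
M\xrightarrow{\zeta}N[1]\xrightarrow{c}E_\zeta[1]\xrightarrow{d}M[1].
\]
We compare the terms with $\eta a=\zeta$ and those with $d\xi=\epsilon$. Terms of either kind exist exactly when $\zeta[1]\epsilon=0$. For any such $\eta$, the octahedral axiom gives a $\xi$ with $d\xi=\epsilon$, $\xi b=c\eta$ and $E_\xi\cong E_\eta$. Fix one such pair $(\eta_0,\xi_0)$. As $\theta$ runs through $\Ext^1(L,N)$, the class $\eta=\eta_0+\theta b$ takes each allowed value $q^{\lambda_\epsilon(N)}$ times, and $\xi=\xi_0+c\theta$ takes each allowed value $q^{\rho_\zeta(L)}$ times. It remains to see that $E_\eta\cong E_\xi$ for every $\theta$.

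Choose $\xi'$ for $\eta$ by the octahedral axiom. Then $(\xi'-\xi)b=0$ and $d(\xi'-\xi)=0$. So $\xi'-\xi=\phi\epsilon=\nu\xi$ for some $\phi$, where $\nu=\phi d$, and $\nu^2\xi=0$. The algebra $\F[\nu]$ is finite-dimensional, so there is a polynomial $p(z)\equiv1 \pmod{z^2}$ such that $\nu p(\nu)$ is nilpotent. Then $\xi'=(1+\nu p(\nu))\xi$ differs from $\xi$ by an automorphism. Hence $E_\xi\cong E_{\xi'}\cong E_\eta$.
\end{proof}

\subsection{Quantum cluster algebras}
Let $\omega$ be the skew-symmetric form on $\Z^m$ with $\omega(e_i,e_j)=\beta(T_i,T_j)$, and put $\Lambda=-\omega$. For $\epsilon\in\Ext^1(L,M)$, let $I_\epsilon\subseteq FM$ be the image of $\C(T,L)\to FM$. There is an exact sequence
\begin{equation}\label{les}
0\to FM/I_\epsilon\to FE_\epsilon\to FL\to\C(T,M[2]).
\end{equation}
The next lemma does not use (H2), so it applies to every admissible cluster-tilting object. (In type (T), its part (2) shows that (H1) then holds automatically.)

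\begin{lemma}\label{index}
\begin{enumerate}
\item $\beta(A,M)=\omega([A],\ind M)$ for $A\in\add T$.
\item $\omega(a,\B d)=a\cdot d$. So $(\Lambda,\B)$ is a compatible pair with $\Lambda\B=-\binom{I_n}{0}$.
\item $\ind E_\epsilon=\ind L+\ind M-\B\,\Dim I_\epsilon$ for $\epsilon\in\Ext^1(L,M)$.
\item If $\mu_kT$ is admissible, its compatible pair is $\mu_k(\Lambda,\B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Proposition \ref{beta} to the conflation defining $\ind M$.

(2) For the two classes in \eqref{exch}, the values of $\rho$ on $T_i$ are $\delta_{ik}$ and $0$. Subtracting gives $\omega(e_i,b_k)=\delta_{ik}$.

(3) In type (T), $\omega$ is non-degenerate, and both sides have the same pairing with each $e_i$. In type (F), we have an exact sequence
\[
0\to\E(T,M)\to\E(T,E_\epsilon)\to\E(T,L)\to I_\epsilon\to0
\]
of $\End_\E(T)$-modules. The module $\E(T,M)$ has a finite projective resolution of class $\ind M$, and \eqref{exch} gives one of class $b_k$ for $S_k$. Take Euler characteristics.

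(4) Let $\Gamma$ be the matrix whose columns are the indices of the summands of $\mu_kT$. Thus $\Gamma e_k=[b_k]_+-e_k$ and $\Gamma e_l=e_l$ for $l\neq k$. Let $\Gamma_0$ be its top left $n\times n$ block. By (1), the new form is $\Lambda'=\Gamma^{\rm tr}\Lambda\Gamma$. By (3), each column of the new matrix satisfies $\Gamma b'_j=\B c_j$ with $c_j\in\Z^n$. Pairing with $\Gamma e_l$ and using (2) for both objects gives $\Gamma_0^{\rm tr}c_j=\alpha_j$. Since $\Gamma^2=1$, we get $\B'=\Gamma\B\Gamma_0^{\rm tr}$. These are the mutation rules of \cite[Section 3]{BZ}.
\end{proof}

Let $\T$ be the quantum torus with basis $X^a$, $a\in\Z^m$, and product $X^aX^c=q^{\Lambda(a,c)}X^{a+c}$. It is a domain. In \cite{BZ} the factor is written $\mathfrak q^{\Lambda(a,c)/2}$, so here $\mathfrak q=q^2$. By the quantum Laurent phenomenon, the quantum cluster variables of $(\Lambda,\B)$ specialize to elements of $\T$; if $\Lambda$ is not integral, first clear denominators and take the corresponding root of $q$. They are determined by the initial variables $X^{e_i}$ and the exchange relations
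\begin{equation}\label{BZrel}
X_kX_k^*=q^{\Lambda'(e_k,[b'_k]_+)}X'^{\,[b'_k]_+}+q^{\Lambda'(e_k,[-b'_k]_+)}X'^{\,[-b'_k]_+}.
\end{equation}
Here $(\Lambda',\B')$ is any seed, $X'^{\,a}$ are its normalized monomials, $X_k=X'^{\,e_k}$, and $X_k^*$ is the new variable. The \emph{quantum cluster algebra} $\A_{q^2}(\Lambda,\B)\subseteq\T$ is generated by all these variables. Frozen variables are not inverted.

\section{A weight function on representations of quivers with potential}
In this section we construct the weights which enter the cluster character. For a representation $H$ of $Q$ and a vertex $k$, put $H_{A_k}=\bigoplus_{a:k\to j}H_j$. For $\eta=(\eta_a)\in H_{A_k}$, let $H^\eta$ be the representation obtained from $H$ by adding a vector $y$ at $k$, which each arrow $a:k\to j$ sends to $\eta_a$.

\begin{theorem}\label{weight}
There is a complex-valued function $w$ on the isomorphism classes of representations of $Q$ over $\F$ such that:
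\begin{enumerate}
\item $w(0)=1$;
\item $w(H)=0$ unless $\Dim H\in2\Z^n$ and all $\partial_aW$ vanish on $H$;
\item if all $\partial_aW$ vanish on $H$, then for every vertex $k$
\[
\sum_{\eta\in H_{A_k}}w(H^\eta)=-|H_{A_k}|\sum_{0\ne\xi\in\Hom(S_k,H)}w\big(H/\xi(S_k)\big).
\]
\end{enumerate}
\end{theorem}

\subsection{Nearby cycles}
Let $\Oo=\F[[s]]$ and $K=\F((s))$. Fix a prime $\ell\nmid q$, an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, a non-trivial additive character $\psi$ of $\F$, and a lift $\sigma\in\operatorname{Gal}(K^{sep}/K)$ of the geometric Frobenius.

Let $Y$ be an $\Oo$-scheme of finite type and $\mathcal G$ a constructible complex on $Y_K$. For $z\in Y(\F)$, let $\Psi_{\mathcal G}(z)$ be the trace of $\sigma$ on the stalk at $z$ of the nearby cycles of $\mathcal G$ \cite{SGA}. For a function $f$ on $Y_K$, we write $\Psi_f$ when $\mathcal G$ is the Artin--Schreier sheaf $\mathcal L_\psi(f)$. We need four facts.
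\begin{itemize}
\item[(N1)] If $p:Y'\to Y$ is smooth, then $\Psi_{f\circ p}=\Psi_f\circ p$.
\item[(N2)] If $c$ is a regular function on $Y$, then $\Psi_{f+c}(z)=\psi(c(z))\Psi_f(z)$.
\item[(N3)] If $Y_{K^{sep}}$ is a finite disjoint union of open subschemes which $\sigma$ permutes without fixing any, then $\Psi_{\mathcal G}=0$.
\item[(N4)] Let $\mathbb G_m$ act on an affine $Y$ over $\Oo$, preserving $f$. Let $Y^0$ be the fixed locus, $Y^+$ the attracting locus and $p:Y^+\to Y^0$ the limit map. Put $\mathcal G=Rp_!\,\mathcal L_\psi(f|_{Y^+})$ on $Y^0_K$. Then for $z_0\in Y^0(\F)$,
\[
\sum_{z\in p^{-1}(z_0)(\F)}\Psi_f(z)=\Psi_{\mathcal G}(z_0).
\]
\end{itemize}
Facts (N1) and (N2) are smooth base change and the projection formula. In (N3), each stalk is a direct sum of summands permuted by $\sigma$ without fixed points. Fact (N4) follows from the trace formula and Richarz's theorem that hyperbolic localization commutes, Galois equivariantly, with nearby cycles on $\mathbb G_m$-monodromic complexes \cite[Theorem 3.3]{Richarz}.

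\subsection{Construction of the weight}
Choose $\theta\in\F_{q^2}\setminus\F$ with conjugate $\bar\theta$, and set
\[
\Oo'=\Oo[t]/\big((t-s\theta)(t-s\bar\theta)\big),\qquad \bar t=s(\theta+\bar\theta)-t.
\]
The special fibre of $\Oo'$ is $\F[t]/(t^2)$, and its generic fibre is $\F_{q^2}((s))$. The element $t-\bar t$ is invertible on the generic fibre, since its square is $s^2(\theta-\bar\theta)^2$.

For a $Q_0$-graded vector space $V$, let $\M_V$ be the affine $\Oo$-scheme of pairs $(x,t)$, where $x$ is a representation of $Q$ on $V$ and $t$ is an endomorphism of $x$ satisfying the equation of $\Oo'$. On the generic fibre define
\[
f_V(x,t)=\tr\big((t-\bar t)^{-1}W(x)\big).
\]
For a representation $H=(V,x)$ over $\F$, put
\[
w(H)=\Psi_{f_V}(x,0).
\]
Since $f_V$ is invariant under base change in $V$, this depends only on the isomorphism class of $H$.

\begin{proof}[Proof of Theorem \ref{weight}]
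Part (1) is clear.

(2) The geometric generic fibre of $\M_V$ decomposes according to the dimension vector $d$ of the $s\theta$-eigenspace of $t$, and $\sigma$ sends $d$ to $\Dim V-d$. By (N3), $w(H)=0$ unless $\Dim V$ is even.

Next, let $u$ be any representation of $Q$ on $V$ over $\F$, and put $\hat u=tu-u\bar t$. Since $t+\bar t$ and $t\bar t$ are scalars, $\hat u$ commutes with $t$. So $(x,t)\mapsto(x+\hat u,t)$ is an automorphism $\phi$ of $\M_V$, and it fixes the points $(x,0)$ of the special fibre. For any operator $C$ commuting with $t$, cyclicity of the trace gives
\[
\tr\big((t-\bar t)^{-1}\hat u_aC\big)=\tr(u_aC).
\]
Every term of $f_V\circ\phi-f_V$ has this form. Hence $f_V\circ\phi=f_V+c$, where $c$ is regular on $\M_V$ and $c(x,0)=\sum_a\tr(u_a\,\partial_aW(x))$ on the special fibre. By (N1) and (N2), $w(H)=\psi(c(x,0))\,w(H)$. If some $\partial_aW(x)$ is nonzero, we can choose $u$ with $\psi(c(x,0))\ne1$, so $w(H)=0$.

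(3) Let $V=H\oplus\F y$ with $y$ at the vertex $k$, and let $\mathbb G_m$ act by scaling $y$, with the sign chosen so that the attracting locus consists of the pairs preserving $H$. The fixed locus is $\M_H\times_\Oo\operatorname{Spec}\Oo'$. Its geometric generic fibre consists of two pieces exchanged by $\sigma$. By (N3) and (N4), the values of $\Psi_{f_V}$ sum to zero on the fibre over the point given by $H$ and $t=0$.

A point $z_{\eta,\xi}$ of this fibre consists of a representation $H^\eta$ and an endomorphism $t$ with $t(H)=0$ and $t(y)=\xi$. Here $\eta\in H_{A_k}$ is arbitrary, and $\xi\in H_k$ is any vector killed by all arrows. The points with $\xi=0$ contribute $\sum_\eta w(H^\eta)$. So it suffices to prove
\begin{equation}\label{slice}
\Psi_{f_V}(z_{\eta,\xi})=w(H/\F\xi)\qquad(\xi\neq0).
\end{equation}

Choose a graded complement $H'$ of $\F\xi$ in $H$. Identify $\Oo y\oplus\Oo\xi$ with $\Oo'$ by $y=1$ and $\xi=t$, and let $\kappa:\Oo'\to\Oo$ be the coefficient of $t$. Let $Y\subseteq\M_V$ be the closed subscheme on which $t$ preserves the decomposition $\Oo'\oplus H'$ and acts on $\Oo'$ by multiplication. It contains $z_{\eta,\xi}$.

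The action map $GL(V_k)\times Y\to\M_V$ is smooth. To see this, let $Z$ be the scheme of $(x,t,v,\mu)$ with $(x,t)\in\M_V$, $v\in V_k$, $\mu\in V_k^*$, $\mu(v)=0$ and $\mu(tv)=1$. It is an affine bundle over the open subscheme of $\M_V\times V_k$ where $v$ and $tv$ are independent, so it is smooth over $\M_V$. Each point of $Z$ gives a $t$-stable decomposition
\[
V_k=\langle v,tv\rangle\oplus(\ker\mu\cap\ker\mu t).
\]
Therefore $GL(V_k)\times Y$ is a $GL(H_k')$-torsor over $Z$, which proves smoothness. By (N1) and the invariance of $f_V$, we may compute $\Psi_{f_V}(z_{\eta,\xi})$ on $Y$.

The projection $p:Y\to\M_{H'}$ is a vector bundle. Indeed, $Q$ has no loops, an $\Oo'$-linear map $\Oo'\to H_j'$ is freely determined by the image of $1$, and an $\Oo'$-linear map $H'_j\to\Oo'$ is freely determined by its composite with $\kappa$. Expand $f_V$ according to the decomposition $V_k=\Oo'\oplus H'_k$ at each passage of a cycle through $k$. The terms which avoid $\Oo'$ add up to $f_{H'}\circ p$. After a cyclic rotation, each other term is
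\[
\tr_{\Oo'}\big(r/(t-\bar t)\big)=\kappa(r),
\]
where $r$ is an $\Oo'$-linear endomorphism of $\Oo'$ depending regularly on the point of $Y$. So $f_V|_Y=f_{H'}\circ p+c$ with $c$ regular on $Y$.

At $z_{\eta,\xi}$, every arrow has its image in $H$ and kills $\xi$. So the terms passing through $\Oo'$ more than once vanish. The remaining terms add up to the coefficient of $\xi$ in $\sum_{a:k\to j}\partial_aW(H)\,\eta_a$, which is zero by hypothesis. Thus $c(z_{\eta,\xi})=0$. Finally $p(z_{\eta,\xi})=(H/\F\xi,0)$, and \eqref{slice} follows from (N1) and (N2).
\end{proof}

\section{Quantum cluster characters and multiplication formulas}
In this section we define the character and prove the multiplication formula for the objects $T_i$ and $T_k^*$. Let $\lr{d,d'}=\sum_id_id_i'-\sum_{a:i\to j}d_id'_j$ be the Euler form of $Q$.

\begin{definition}\label{char}
For $M\in\E$ and a pair $\mathbf U=(U_1\subseteq U_2)$ of submodules of $FM$, put
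\[
d_i=\Dim U_i,\qquad h=\tfrac12(d_2-d_1),\qquad \gamma=\ind M-\tfrac12\B(d_1+d_2).
\]
The \emph{quantum cluster character} of $M$ is
\[
X_M=\sum_{\mathbf U}\Theta(\mathbf U),\qquad
\Theta(\mathbf U)=w(U_2/U_1)\,q^{\lr{h,h}+\gamma\cdot h}\,X^\gamma .
\]
Let $\varphi:\Ha(\E)\to\T$ be the linear map with $\varphi(u_M)=X_M$.
\end{definition}

By Theorem \ref{weight}(2), only pairs with $h\in\Z^n$ contribute. So all exponents in $X_M$ lie in $\ind M+\B\Z^n$. The coefficient of $X^{\ind M}$ is $1$, and in particular $X_M\neq0$. We have $X_{T_i}=X^{e_i}$ and
\[
X_{T_k^*}=X^{g^+}+X^{g^-},\qquad\text{where } g^+=[A_k']-e_k,\quad g^-=[A_k]-e_k .
\]

\begin{theorem}\label{initial}
For $L=T_i$ $(i\le m)$ or $L=T_k^*$ $(k\le n)$, and for every $M\in\E$, we have $\varphi(u_Lu_M)=X_LX_M$.
\end{theorem}
\begin{proof}
Put $g=\ind M$ and $N=FM$. By Lemma \ref{index}(2), for any $a\in\Z^m$,
\begin{equation}\label{shift}
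X^a\,\Theta(\mathbf U)=q^{-\omega(a,g)+a\cdot d_1}\cdot w(U_2/U_1)\,q^{\lr{h,h}+(\gamma+a)\cdot h}X^{\gamma+a}.
\end{equation}

\noindent\textbf{The case $L=T_i$.} Here $\epsilon$ is an element of $N_i$, it generates $I_\epsilon$, and $FE_\epsilon=N/I_\epsilon$. (For $i>n$, read $N_i=0$.) Pairs of submodules of $FE_\epsilon$ correspond to the pairs $\mathbf U$ with $\epsilon\in(U_1)_i$. By Lemma \ref{index}(3), such a pair contributes with the same $h$ and with exponent $\gamma+e_i$. Each $\mathbf U$ occurs for $q^{e_i\cdot d_1}$ classes $\epsilon$, and $\beta(T_i,M)=\omega(e_i,g)$. Now \eqref{shift} with $a=e_i$ gives the result.

\smallskip
\noindent\textbf{The case $L=T_k^*$.} Write $A,A',S,\alpha$ for $A_k,A'_k,S_k,\alpha_k$. Write the triangles of \eqref{exch} as
\[
L\xrightarrow{\iota}A\xrightarrow{\pi}T_k\xrightarrow{\delta}L[1],\qquad T_k\to A'\to L\xrightarrow{\delta'}T_k[1].
\]
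By Proposition \ref{beta} and Lemma \ref{index}(1),
\begin{equation}\label{twobeta}
\beta(L,M)=\omega(g^+,g)+\lambda_{\delta'}(M)=\omega(g^-,g)+\lambda_\delta(M).
\end{equation}
For a pair $V_1\subseteq V_2$ in $FE_\epsilon$, let $\nu\in\{0,1,2\}$ be the number of $V_i$ which map onto $FL=S$. By \eqref{les} and Lemma \ref{index}(3), if the preimages of $V_1,V_2$ in $N$ have dimension vectors $d',d''$, the exponent of the pair is
\begin{equation}\label{expo}
g+g^+-\tfrac12\B(d'+d''+\nu\alpha).
\end{equation}
Let $\Sigma_\nu$ be the total contribution to $\varphi(u_Lu_M)$ of the pairs of type $\nu$.

\smallskip
\noindent\textbf{Step 1: $\nu=0$.} These pairs correspond to the pairs $\mathbf U$ with $I_\epsilon\subseteq U_1$. The map $A'\to L$ is a right $\add T$-approximation, so $I_\epsilon$ is generated by the image of $\epsilon$ in $N_{A'}$. The sequence $\Ext^1(L,M)\to N_{A'}\to N_k$ is exact, and its first map has kernel of dimension $\lambda_{\delta'}(M)$. The cokernel of $(U_1)_{A'}\to(U_1)_k$ is dual to $\Hom(U_1,S)$. So the number of $\epsilon$ with $I_\epsilon\subseteq U_1$ is
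\[
q^{\lambda_{\delta'}(M)}\,\big|\ker\big((U_1)_{A'}\to(U_1)_k\big)\big|=q^{\lambda_{\delta'}(M)+g^+\cdot d_1}\,|\Hom(U_1,S)|.
\]
By \eqref{shift}, \eqref{twobeta} and \eqref{expo},
\begin{equation}\label{S0}
\Sigma_0=\sum_{\mathbf U}|\Hom(U_1,S)|\;X^{g^+}\Theta(\mathbf U).
\end{equation}

\noindent\textbf{Step 2: submodules mapping onto $S$.} The module $S=FL$ is spanned by $\delta$. So $FE_\epsilon\to S$ is onto exactly when $\epsilon[1]\delta=0$, that is, when $\epsilon=\eta_0\iota$ for some $\eta_0\in N_A$. In this case, completing $(1_L,\eta_0)$ to a morphism of triangles gives a lift $y_0\in(FE_\epsilon)_k$ of $\delta$ such that $y_0\pi$ is the image of $\eta_0$.

As $v$ runs through $N_k$, the element $\eta=\eta_0+v\pi$ runs through the solutions of $\eta\iota=\epsilon$, each $q^{\lambda_\delta(M)}$ times. Viewing $\eta$ as a map $P_A\to N$, we have
\begin{equation}\label{Ieps}
I_\epsilon=\eta\big(\ker(P_A\to P_k)\big).
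\end{equation}
A submodule $V\subseteq FE_\epsilon$ which maps onto $S$ and has preimage $U\subseteq N$ is spanned by $U/I_\epsilon$ and $y_0+v$, where $v\in N_k$ is unique modulo $U_k$. Conversely, given a submodule $U$ and $v\in N_k$, we obtain such a $V$ exactly when $\eta\in U_A$; the inclusion $I_\epsilon\subseteq U$ then follows from \eqref{Ieps}. In this case $V\cong(U/I_\epsilon)^\eta$.

Therefore, for fixed $U$, summing over all $(\epsilon,V)$ with the factor $q^{-\beta(L,M)}$ amounts, by \eqref{twobeta}, to applying
\begin{equation}\label{rule}
q^{-\omega(g^-,g)}\,|U_k|^{-1}\sum_{\eta\in U_A}.
\end{equation}

\noindent\textbf{Step 3: $\nu=2$.} Such a pair is determined by $V_1$ and by the preimage $U_2\supseteq U_1$ of $V_2$, and $V_2/V_1\cong U_2/U_1$. Apply \eqref{rule} to $U=U_1$. This gives the factor $q^{-\omega(g^-,g)+g^-\cdot d_1}$, and the exponent \eqref{expo} is $\gamma+g^-$. By \eqref{shift},
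\begin{equation}\label{S2}
\Sigma_2=X^{g^-}X_M .
\end{equation}

\noindent\textbf{Step 4: $\nu=1$.} Let $U_0\subseteq U_2$ be the preimages of $V_1\subseteq V_2$, and put $H=U_2/U_0$. Apply \eqref{rule} to $U=U_2$, and let $\bar\eta\in H_A$ be the image of $\eta$. We must impose $I_\epsilon\subseteq U_0$, and then $V_2/V_1\cong H^{\bar\eta}$. By \eqref{Ieps}, this condition says that $\bar\eta$ factors through the radical of $P_k$, that is, that $H^{\bar\eta}$ is a $J$-module. If it fails, the nilpotent representation $H^{\bar\eta}$ has weight zero by Theorem \ref{weight}(2). So the condition can be dropped. By Theorem \ref{weight}(3), the sum of the weights for fixed $U_0\subseteq U_2$ is
\[
q^{-\omega(g^-,g)}\frac{|(U_0)_A|}{|(U_2)_k|}\sum_{\bar\eta\in H_A}w(H^{\bar\eta})
=-q^{-\omega(g^-,g)+g^-\cdot d_2}\sum_{0\neq\xi:S\to H}w(H/\xi(S)).
\]
Giving $(U_0,\xi)$ is the same as giving a submodule $U_1\subseteq U_2$ and a nonzero map $U_1\to S$, with kernel $U_0$. Then $H/\xi(S)=U_2/U_1$. In terms of the data of $\mathbf U=(U_1,U_2)$, the pair $(V_1,V_2)$ has exponent $\gamma+g^+$, and half of $\Dim V_2/V_1$ is $h+\alpha$. Hence
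\[
\Sigma_1=-\sum_{\mathbf U}\big(|\Hom(U_1,S)|-1\big)\,w(U_2/U_1)\,q^{c}\,X^{\gamma+g^+},
\]
where
\[
c=-\omega(g^-,g)+g^-\cdot d_2+\lr{h+\alpha,h+\alpha}+(\gamma+g^+)\cdot(h+\alpha).
\]
We have
\begin{align*}
-\omega(g^-,g)+g^-\cdot d_2&=-\omega(g^-,\gamma)+g^-\cdot h,\\
\lr{h+\alpha,h+\alpha}&=\lr{h,h}-(g^++g^-)\cdot h+1,\\
(\gamma+g^+)\cdot(h+\alpha)&=\gamma\cdot h+g^+\cdot h+\gamma_k-1,
\end{align*}
and $\gamma_k=-\omega(b_k,\gamma)$ with $b_k=g^+-g^-$. So $c=\lr{h,h}+\gamma\cdot h-\omega(g^+,\gamma)$, and
\begin{equation}\label{S1}
\Sigma_1=-\sum_{\mathbf U}\big(|\Hom(U_1,S)|-1\big)\,X^{g^+}\Theta(\mathbf U).
\end{equation}
Adding \eqref{S0}, \eqref{S2} and \eqref{S1} gives $(X^{g^+}+X^{g^-})X_M$.
\end{proof}

\section{Realizations of quantum cluster algebras via Hall algebras}
In this section we extend Theorem \ref{initial} to all reachable rigid objects and determine the kernel of the resulting homomorphism.

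\subsection{Propagation along mutations}
Put
\[
\R=\{a\in\Ha(\E)\mid \varphi(au)=\varphi(a)\varphi(u)\text{ for all }u\in\Ha(\E)\}.
\]
This is a subalgebra on which $\varphi$ is a homomorphism. It is closed under division in the following sense:
\begin{equation}\label{divide}
u_R\in\R\ \text{ and }\ u_Ra\in\R\quad\Longrightarrow\quad a\in\R .
\end{equation}
Indeed, $X_R\,\varphi(au)=\varphi(u_Rau)=X_R\,\varphi(a)\varphi(u)$, and $X_R$ is a nonzero element of a domain.

In the next two lemmas, $T'$ is any admissible cluster-tilting object. We write $T_k'^{*}$, $F'$, $\ind'$, $\omega'$, $b'_k$ for the data attached to it. The map $\varphi$ is still the one attached to $T$.

\begin{lemma}\label{ranktwo}
Let $i\ne j$ be at most $n$. Let $Y$ be indecomposable, with $[T'_j,Y]^1=1$ and $[T_l',Y]^1=0$ for $l\neq i,j$. If $\R$ contains $u_Y$, $u_{T_i'^*}$ and all $u_{T'_l}$, then it contains $u_{T_j'^*}$.
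\end{lemma}
\begin{proof}
First, $u_M\in\R$ whenever $F'M$ is supported at $i$. Indeed, such an $M$ is $R\oplus(T_i'^*)^{\oplus a}$ with $R\in\add T'$. By \eqref{les}, the product $u_R(u_{T_i'^*})^a$ is a nonzero multiple of $u_M$ plus terms of the same kind with smaller $a$. The claim follows by induction on $a$. Call these objects \emph{negligible}.

Say that $M$ has \emph{level} $r$ if $\Dim F'M=r\alpha_i+\alpha_j$ and $F'M$ has no direct summand $S_i$. The object $Y$ has some level, because $F'Y$ is indecomposable. Let $M$ have level $r>0$. The arrows between $i$ and $j$ all point the same way. By \eqref{les} and the Calabi--Yau duality:
\begin{itemize}
\item a class in $\Ext^1(T_i',M)$ is a vector in $(F'M)_i$, and $F'E_\epsilon$ is the quotient of $F'M$ by the submodule it generates;
\item a class in $\Ext^1(M,T_i')$ is a linear form on $(F'M)_i$, and $F'E_\epsilon$ is the largest submodule of $F'M$ on which it vanishes.
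\end{itemize}

Suppose the arrows go from $i$ to $j$. Every nonzero vector at $i$ generates a submodule containing $(F'M)_j$, so nonzero classes of the first kind have negligible middle terms. Nonzero classes of the second kind have middle terms of level $r-1$ and index $\ind'M+e_i$.

Suppose the arrows go from $j$ to $i$. Then $F'M$ is generated by $(F'M)_j$, so nonzero classes of the second kind have negligible middle terms. Nonzero classes of the first kind have middle terms of level $r-1$ and index $\ind'M+e_i-b_i'$.

In either case the split terms cancel in
\[
q^{\beta(M,T_i')}\,u_Mu_{T_i'}-q^{\beta(T_i',M)}\,u_{T'_i}u_M .
\]
Modulo $\R$ and up to a sign independent of $M$, what remains is a sum of $q^r-1$ basis elements of level $r-1$ with a common index. This index and the two exponents depend only on $r$ and $\ind'M$, by Proposition \ref{beta} and Lemma \ref{index}(1).

Starting from $u_Y\in\R$ and repeating this operation, we find in $\R$ a nonempty positive combination of objects of level $0$ with a common index. Such an object is $R\oplus T_j'^*$ with $R\in\add T'$, and the index determines $R$. So $u_{R\oplus T_j'^*}\in\R$. The other terms of $u_Ru_{T_j'^*}$ are negligible, so this product lies in $\R$. Now apply \eqref{divide}.
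\end{proof}

For $k\le n$, let $A,A'$ be the middle terms in \eqref{exch} for $T'$, and put
\[
z_k(T')=u_{T_k'\oplus T_k'^*}-u_A-u_{A'} .
\]
Write $z=z_k(T')$, $x=u_{T'_k}$, $x^*=u_{T_k'^*}$ and $b=\beta(T'_k,T_k'^*)$. Then $\omega'(e_k,[A'])=b$ and $\omega'(e_k,[A])=b-1$, and \eqref{hall} gives
\begin{equation}\label{xx}
xx^*=q^{-b}(z+qu_A+u_{A'}),\qquad x^*x=q^{b-1}(z+u_A+qu_{A'}).
\end{equation}

\begin{lemma}\label{parity}
If $\R$ contains $u_{T_k'^*}$ and all $u_{T'_l}$, then $\varphi(z_k(T'))=0$.
\end{lemma}
\begin{proof}
By \eqref{xx}, $z\in\R$. We have $xu_A=q^{2-2b}u_Ax$ and $xu_{A'}=q^{-2b}u_{A'}x$. Substituting \eqref{xx} in $(xx^*)x=x(x^*x)$ gives $xz=q^{1-2b}zx$.

Suppose $\varphi(z)\neq0$, and fix a total order on $\Z^m$ compatible with addition. Let $g,\gamma,\gamma'$ be the leading exponents of $\varphi(x)$, $\varphi(z)$ and $X_{A'}$. Applying $\varphi$ to the commutation relations and comparing leading terms gives $\omega(g,\gamma)=b-\frac12$ and $\omega(g,\gamma')=b$. By Lemma \ref{index}(3), the indices of $T'_k\oplus T_k'^*$, $A$ and $A'$ with respect to $T$ agree modulo $\B\Z^n$. Hence $\gamma-\gamma'\in\B\Z^n$, and $\omega(g,\gamma-\gamma')$ is an integer by Lemma \ref{index}(2). This is a contradiction.
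\end{proof}

\subsection{The realization theorem}
Call a cluster-tilting object \emph{reachable} if it is joined to $T$ by a sequence of mutations in which all objects are admissible. A \emph{reachable rigid object} is an object of $\add T'$ for some reachable $T'$. Let $\Ha^{ex}(\E)$ be the subalgebra generated by the $u_R$ for these objects $R$. We say that $\E$ has a \emph{cluster structure} if every iterated mutation of $T$ is admissible.

In that case the elements $z_k(T')$ with $T'$ reachable lie in $\Ha^{ex}(\E)$, by \eqref{xx}. Let $\I$ be the smallest two-sided ideal of $\Ha^{ex}(\E)$ which contains them and is \emph{saturated}: if $R$ is reachable rigid and $u_Ra$ or $au_R$ lies in $\I$, then $a\in\I$.

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}
\item The multiplication formula \eqref{mult} holds for every reachable rigid $R$ and every $M\in\E$. In particular, $\varphi:\Ha^{ex}(\E)\to\T$ is a homomorphism of algebras.
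\item If $T'=\mu_{k_r}\cdots\mu_{k_1}T$ is reached through admissible objects, then the $X_R$ with $R\in\add T'$ are the quantum cluster monomials of the seed $\mu_{k_r}\cdots\mu_{k_1}(\Lambda,\B)$.
\item If $\E$ has a cluster structure, then $\varphi$ induces an isomorphism
\[
\Ha^{ex}(\E)/\I\ \cong\ \A_{q^2}(\Lambda,\B).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We show by induction along mutations that $\R$ contains all $u_{T'_l}$ and all $u_{T_k'^*}$ for every reachable $T'$. For $T'=T$ this is Theorem \ref{initial}. Let $T'=\mu_iT''$, with the claim known for $T''$. Then $\R$ contains all $u_{T'_l}$, and it contains $u_{T_i'^*}=u_{T''_i}$. For $j\ne i$, apply Lemma \ref{ranktwo} with $Y=T_j''^*$.

(2) For $R,R'\in\add T'$ we have $u_Ru_{R'}=q^{-\omega'([R],[R'])}u_{R\oplus R'}$. So the $X_R$ are the normalized monomials in the $X_{T'_l}$. By Lemma \ref{parity} and \eqref{xx},
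\[
X_{T'_k}X_{T_k'^*}=q^{-\omega'(e_k,[A'])}X_{A'}+q^{-\omega'(e_k,[A])}X_A .
\]
By admissibility, $[A']=[b'_k]_+$ and $[A]=[-b_k']_+$. By Lemma \ref{index}(4), the displayed equation is the exchange relation \eqref{BZrel}. Since $\T$ is a domain, the claim follows by induction on $r$.

(3) By (2), the image of $\Ha^{ex}(\E)$ is $\A_{q^2}(\Lambda,\B)$. The kernel is saturated, and it contains all $z_k(T')$ by Lemma \ref{parity}. So it contains $\I$.

For the converse, let $\mathcal P_0$ be the span of the $u_R$ with $R\in\add T$. The map $\varphi$ identifies it with the span of the $X^a$, $a\in\mathbb N^m$. Put
\[
\mathcal P=\{a\in\Ha^{ex}(\E)\mid u_Ra\in\mathcal P_0+\I\text{ for some }R\in\add T\}.
\]
This is a subalgebra, because $u_R\mathcal P_0=\mathcal P_0u_R$. Saturation gives $\mathcal P\cap\ker\varphi\subseteq\I$. So it suffices to show that $\mathcal P$ contains the summands of every reachable cluster-tilting object.

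Suppose that this holds for $T'$, and let $x=u_{T'_k}$ and $x^*=u_{T_k'^*}$. By \eqref{xx}, $xx^*\in\mathcal P$. Since $\varphi(x^*)\in\T$, there are $R\in\add T$ and $p\in\mathcal P_0$ with $\varphi(x^*u_R)=\varphi(p)$. Then $x(x^*u_R-p)$ lies in $\mathcal P\cap\ker\varphi\subseteq\I$, so $x^*u_R-p\in\I$. Write $u_Rp=p'u_R$ with $p'\in\mathcal P_0$. Then $(u_Rx^*-p')u_R\in\I$, so $u_Rx^*-p'\in\I$ and $x^*\in\mathcal P$. This completes the induction.
\end{proof}

\subsection{Cluster categories and examples}
Let $(Q,W)$ be a Jacobi-finite quiver with potential over $\F_q$. Its cluster category $\C_{Q,W}$ is Hom-finite and 2-Calabi--Yau, and has a cluster-tilting object whose endomorphism algebra is the Jacobian algebra \cite{Amiot,KY}. If $W$ is non-degenerate, then $\C_{Q,W}$ has a cluster structure \cite{KY}.

\begin{corollary}
Let $(Q,W)$ be Jacobi-finite and non-degenerate, with $\det B\ne0$. Then $\Ha^{ex}(\C_{Q,W})/\I\cong\A_{q^2}(\Lambda,B)$. Every triangle autoequivalence $\Phi$ of $\C_{Q,W}$ which sends $T$ to a reachable object induces an automorphism of $\A_{q^2}(\Lambda,B)$, with $X_R\mapsto X_{\Phi R}$ for all reachable rigid $R$.
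\end{corollary}
\begin{proof}
The first claim is Theorem \ref{main}(3). The form $\beta$ is unique, so $\Phi$ acts on $\Ha(\C_{Q,W})$. It permutes the reachable cluster-tilting objects, so it preserves $\Ha^{ex}(\C_{Q,W})$ and $\I$.
\end{proof}

\begin{remark}\label{singular}
For any $Q$, attaching a new source $i'\to i$ to each vertex $i$ gives a quiver with $\det B=1$, as in \cite[Section 3.2]{FuZ}. This creates no cycles, so it preserves Jacobi-finiteness and rigidity, and rigid potentials are non-degenerate \cite{DWZ}. Now mutate only at the old vertices. By Theorem \ref{main}, for every Jacobi-finite rigid $(Q,W)$ over $\F_q$, the quantum cluster algebra of $Q$ with principal coefficients is the image of the subalgebra generated by the resulting rigid objects. This covers all acyclic quivers, and the quivers of triangulated surfaces with non-empty boundary \cite{LF}.
\end{remark}

\begin{example}
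Let $\E$ be the module category of the preprojective algebra of type $A_2$, with simple modules $L,L^*$ and indecomposable projectives $A,A'$. Take $T=L\oplus A\oplus A'$, so that $J=\F$. The element $u_{L\oplus L^*}-u_A-u_{A'}$ is nonzero in $\Ha(\E)$, while $X_{L\oplus L^*}=X_A+X_{A'}$.

Theorem \ref{weight}(3) gives $w(\F^2)=1-q$. The middle coefficient of $X_{L^*\oplus L^*}$ receives $q+1$ from the pairs $U_1=U_2$ given by lines, and $(1-q)q^{-1}$ from the pair $0\subseteq\F^2$. The total is $q+q^{-1}$. This is the normalized number of points of the projective line over $\F_{q^2}$, as the parameter $q^2$ requires.
\end{example}

\begin{thebibliography}{99}
\bibitem{Amiot} C. Amiot, Cluster categories for algebras of global dimension 2 and quivers with potential, Ann. Inst. Fourier 59 (2009).
\bibitem{BW} H. Bao, W. Wang, Canonical bases arising from quantum symmetric pairs, Invent. Math. 213 (2018).
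\bibitem{BR} A. Berenstein, D. Rupel, Quantum cluster characters of Hall algebras, Selecta Math. 21 (2015).
\bibitem{BZ} A. Berenstein, A. Zelevinsky, Quantum cluster algebras, Adv. Math. 195 (2005).
\bibitem{Bridgeland} T. Bridgeland, Quantum groups via Hall algebras of complexes, Ann. of Math. 177 (2013).
\bibitem{BIRS} A. Buan, O. Iyama, I. Reiten, J. Scott, Cluster structures for 2-Calabi--Yau categories and unipotent groups, Compos. Math. 145 (2009).
\bibitem{BMRRT} A. Buan, B. Marsh, M. Reineke, I. Reiten, G. Todorov, Tilting theory and cluster combinatorics, Adv. Math. 204 (2006).
\bibitem{CC} P. Caldero, F. Chapoton, Cluster algebras as Hall algebras of quiver representations, Comment. Math. Helv. 81 (2006).
\bibitem{CK} P. Caldero, B. Keller, From triangulated categories to cluster algebras, Invent. Math. 172 (2008).
\bibitem{CCJ} R. Canesin, P. Cao, G. Janssens, Additive categorification of the monoidal $\Lambda$-invariant, arXiv:2605.03925.
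\bibitem{CDZ} X. Chen, M. Ding, H. Zhang, The cluster multiplication theorem for acyclic quantum cluster algebras, Int. Math. Res. Not. (2023).
\bibitem{Davison} B. Davison, Positivity for quantum cluster algebras, Ann. of Math. 187 (2018).
\bibitem{SGA} P. Deligne, Le formalisme des cycles \'evanescents, SGA 7, Exp. XIII; Th\'eor\`emes de finitude en cohomologie $\ell$-adique, SGA $4\frac12$.
\bibitem{DWZ} H. Derksen, J. Weyman, A. Zelevinsky, Quivers with potentials and their representations I, Selecta Math. 14 (2008).
\bibitem{Efimov} A. Efimov, Quantum cluster variables via vanishing cycles, arXiv:1112.3601.
\bibitem{FZ} S. Fomin, A. Zelevinsky, Cluster algebras I: Foundations, J. Amer. Math. Soc. 15 (2002).
\bibitem{FK} C. Fu, B. Keller, On cluster algebras with coefficients and 2-Calabi--Yau categories, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{FPZ} C. Fu, L. Peng, H. Zhang, Quantum cluster characters of Hall algebras revisited, Selecta Math. 29 (2023).
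\bibitem{FuZ} C. Fu, H. Zhang, Acyclic quantum cluster algebras via Hall algebras associated to cluster categories, arXiv:2609.14388.
\bibitem{GLS} C. Geiss, B. Leclerc, J. Schr\"oer, Cluster structures on quantum coordinate rings, Selecta Math. 19 (2013).
\bibitem{Gorsky} M. Gorsky, Semi-derived and derived Hall algebras for stable categories, Int. Math. Res. Not. (2018).
\bibitem{GH} M. Gorsky, F. Haiden, Counting in Calabi--Yau categories, with applications to Hall algebras and knot polynomials, arXiv:2409.10154.
\bibitem{Hubery} A. Hubery, From triangulated categories to Lie algebras: a theorem of Peng and Xiao, Contemp. Math. 406 (2006).
\bibitem{IY} O. Iyama, Y. Yoshino, Mutation in triangulated categories and rigid Cohen--Macaulay modules, Invent. Math. 172 (2008).
\bibitem{KR} B. Keller, I. Reiten, Cluster-tilted algebras are Gorenstein and stably Calabi--Yau, Adv. Math. 211 (2007).
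\bibitem{KY} B. Keller, D. Yang, Derived equivalences from mutations of quivers with potential, Adv. Math. 226 (2011).
\bibitem{KS} M. Kontsevich, Y. Soibelman, Stability structures, motivic Donaldson--Thomas invariants and cluster transformations, arXiv:0811.2435.
\bibitem{LF} D. Labardini-Fragoso, Quivers with potentials associated to triangulated surfaces, Proc. Lond. Math. Soc. 98 (2009).
\bibitem{LW} M. Lu, W. Wang, Hall algebras and quantum symmetric pairs I: Foundations, Proc. Lond. Math. Soc. 124 (2022).
\bibitem{Nagao} K. Nagao, Donaldson--Thomas theory and cluster algebras, Duke Math. J. 162 (2013).
\bibitem{Palu} Y. Palu, Cluster characters for 2-Calabi--Yau triangulated categories, Ann. Inst. Fourier 58 (2008).
\bibitem{Qin} F. Qin, Quantum cluster variables via Serre polynomials, J. Reine Angew. Math. 668 (2012).
\bibitem{Richarz} T. Richarz, Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles, J. Algebraic Geom. 28 (2019).
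\bibitem{Rupel} D. Rupel, Quantum cluster characters for valued quivers, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{Toen} B. To\"en, Derived Hall algebras, Duke Math. J. 135 (2006).
\bibitem{XX} J. Xiao, F. Xu, Hall algebras associated to triangulated categories, Duke Math. J. 143 (2008).
\bibitem{XXY} J. Xiao, F. Xu, F. Yang, Motivic cluster multiplication formulas in 2-Calabi--Yau categories, preprint (2023).
\bibitem{XC} F. Xu, X. Chen, Hall algebras for odd periodic triangulated categories, arXiv:1001.4353.
\end{thebibliography}
\end{document}
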